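\documentclass{amsart}
\usepackage{amssymb,amsmath,xcolor,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\B}{\mathcal{B}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\schub}{\mathfrak{S}}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Nil}{Nil}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\codim}{codim}
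\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Schubert calculus in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that general Schubert varieties in a flag variety of type $A$ meet transversally in every characteristic. The structure constants of Schubert polynomials therefore count flags, without multiplicity, over every algebraically closed field. This extends a theorem of Vakil and of Belkale from Grassmannians to all flag varieties of type $A$. More generally, we show that the classical and quantum Schubert problems of a simple group are all transverse if and only if the characteristic is good. In characteristic $2$ we exhibit, in each type other than $A$, a classical problem with fewer solutions than Schubert calculus predicts. As an application, we prove that every Schubert problem of type $A$ has the same Galois group over $\mathbb{Q}$ as over $\mathbb{C}$.
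\end{abstract}

\maketitle

\section{Introduction}

The \emph{Schubert polynomials} $\{\schub_w\}$ of Lascoux and Sch\"utzenberger \cite{LS82} are a basis for the polynomial ring that contains the Schur polynomials. Their structure constants, defined by
\[\schub_u\schub_v=\sum_w c_{u,v}^w\schub_w,\]
are nonnegative integers generalizing the Littlewood--Richardson coefficients. The wish to understand these numbers has prompted the construction of many other bases, including the slide polynomials of Assaf and Searles \cite{AS17} and the dual immaculate slide polynomials of Mason and Searles \cite{MS21}. No positive combinatorial rule for $c_{u,v}^w$ is known in general; see \cite{HY26,PR25,Yu26} for recent work.

The classical reason for nonnegativity is that $c_{u,v}^w$ counts the flags in $\mathbb{C}^n$ lying on three Schubert varieties in general position. It is natural to ask whether this count depends on the field. The Chow ring of the flag variety is the same in all characteristics, but it counts solutions with multiplicity. Kleiman's theorem \cite{Kle74} that the multiplicities equal $1$ requires characteristic zero, and Kleiman showed that for arbitrary subvarieties it fails in characteristic $p$, even on a Grassmannian. The simplest phenomenon of this kind is that a general point of the plane lies on two tangents to a smooth conic, but on only one in characteristic $2$.

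Sottile \cite{Sot03} proved transversality in every characteristic for Schubert conditions of codimension one on Grassmannians and certain related varieties. Arbitrary Schubert conditions on Grassmannians were treated by Vakil \cite{Vak06b} and by Belkale \cite{Bel06}, and Belkale later treated rational curves in Grassmannians \cite{Bel08}. Vakil's proof uses his geometric Littlewood--Richardson rule \cite{Vak06a}, and he proposed that the method should extend to flag varieties. Belkale's proof accompanies his proof of the Horn recursion. To our knowledge the question has remained open for general flag varieties. We answer it without producing, or needing, a rule for $c_{u,v}^w$.

Write $X_w(E)$ for the Schubert variety of class $\schub_w$ determined by a complete flag $E$, and $w_0$ for the longest permutation in $S_n$.

\begin{theorem}\label{thm:typeA}
Let $k$ be any algebraically closed field, and let $u,v,w\in S_n$ satisfy $\ell(u)+\ell(v)=\ell(w)$. For general complete flags $E^1,E^2,E^3$ in $k^n$, the scheme
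\[X_u(E^1)\cap X_v(E^2)\cap X_{w_0w}(E^3)\]
consists of exactly $c_{u,v}^w$ reduced points.
\end{theorem}

This is a special case of a result for the flag varieties $G/P$ of any simple group $G$. By a \emph{Schubert problem} we mean the problem of finding the maps $\PP^1\to G/P$ of a given degree that send fixed points $t_1,\ldots,t_r$ into given Schubert cells (Definition~\ref{def:problem}). Degree zero is classical Schubert calculus, and the problems of positive degree are those of small quantum cohomology. The \emph{bad} primes are $2$ in types $B$, $C$, $D$; $2$ and $3$ in types $G_2$, $F_4$, $E_6$, $E_7$; and $2$, $3$ and $5$ in type $E_8$. All other characteristics, including zero, are \emph{good}.

\begin{theorem}\label{thm:good}
Suppose the characteristic is good for $G$, and fix distinct points $t_1,\ldots,t_r$. There is a dense open set of $r$-tuples of Borel subgroups for which every Schubert problem, on every $G/P$ and in every degree, is transverse.
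\end{theorem}

The hypothesis on the characteristic cannot be weakened.

\begin{theorem}\label{thm:bad}
Suppose the characteristic $p$ is bad for $G$. Then some Schubert problem is not transverse for a general tuple of Borel subgroups. If $p=2$, or if $G$ has type $G_2$, there is such a problem of degree zero whose number of solutions is smaller than its intersection number.
\end{theorem}

Thus Schubert calculus for $G$ is transverse exactly in good characteristic. If only degree zero is considered, five pairs $(G,p)$ remain undecided. They appear in the last column of Figure~\ref{fig:summary}.

\begin{figure}[ht]
\begin{center}
\begin{tabular}{|l|c|c|c|}
\hline
 & always transverse & fails in degree zero & fails in some degree\\ \hline\hline
{\color{gray}Grassmannians} & {\color{gray}all $p$} & & \\ \hline
$A_n$ & all $p$ & & \\ \hline
$B_n$, $C_n$, $D_n$ & $p\neq 2$ & $p=2$ & \\ \hline
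$G_2$ & $p\neq 2,3$ & $p=2,3$ & \\ \hline
$F_4$, $E_6$, $E_7$ & $p\neq 2,3$ & $p=2$ & $p=3$\\ \hline
$E_8$ & $p\neq 2,3,5$ & $p=2$ & $p=3,5$\\ \hline
\end{tabular}
\end{center}
\caption{Transversality of Schubert problems for general flags. The {\color{gray}gray} row is due to Vakil and Belkale.}\label{fig:summary}
\end{figure}

Since no prime is excluded in type $A$, our results also have a consequence in characteristic zero. A Schubert problem with finitely many solutions has a \emph{Galois group}, which permutes the solutions for generic flags; see \cite{Vak06b,SY21}. The group over $\mathbb{C}$ is the monodromy group. The group over $\mathbb{Q}$, which is the one sampled by reduction modulo primes, could a priori be larger.

\begin{theorem}\label{thm:galois}
Let $w_1,\ldots,w_r\in S_n$ have lengths summing to $\binom{n}{2}$ and nonzero intersection number. The Galois groups of the corresponding Schubert problem over $\mathbb{Q}$ and over $\mathbb{C}$ are equal.
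\end{theorem}

Our method treats all Schubert problems at once. A nontransverse solution gives a nilpotent Higgs field on $\PP^1$, and we show that these Higgs fields form an isotropic subvariety of a cotangent bundle. Isotropy of the global nilpotent cone, and the deduction that a general bundle is \emph{very stable}, are due to Laumon \cite{Lau88}, with extensions to all groups by Faltings \cite{Fal93} and Ginzburg \cite{Gin01}. Dimension bounds of this kind in positive characteristic appear in Lusztig's work on quivers \cite{Lus91} and, for Higgs fields without poles, in \cite{AGKRRV}. Proposition~\ref{prop:dimension} is a version of these results, which we prove from scratch. The new point is that it replaces generic smoothness in Schubert calculus.

\subsection{Organization}
Section~\ref{sec:background} fixes notation and defines Schubert problems. In Section~\ref{sec:higgs} we translate failure of transversality into the existence of a nilpotent Higgs field. Section~\ref{sec:good} contains the proofs of Theorems~\ref{thm:typeA} and~\ref{thm:good}, followed by two corollaries. We prove Theorem~\ref{thm:bad} in Section~\ref{sec:bad}, first by explicit examples and then by a dimension count. Theorem~\ref{thm:galois} is proved in Section~\ref{sec:galois}, and the explicit examples are tabulated in the Appendix. Throughout, \emph{general} means belonging to a suitable dense open set.

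\section{Background on Schubert problems}\label{sec:background}

Let $k$ be an algebraically closed field of characteristic $p\ge 0$, and let $G$ be a connected reductive group over $k$ with irreducible root system. Fix a maximal torus and a Borel subgroup $T\subseteq B$, and let $U$ be the unipotent radical of $B$. Subgroups always carry their reduced structure. Lie algebras are written in Fraktur, with $\fn=\Lie U$. Let $\B=G/B$ be the variety of Borel subgroups, and let $N=\dim\B$.

Let $P\supseteq B$ be parabolic. If $x\in G/P$ has stabilizer $P_x$, the tangent space at $x$ is $\fg/\fp_x$ and the cotangent space is the annihilator $\fp_x^\perp\subseteq\fg^*$. In particular,
\[T^*\B=\{(B',\xi)\in\B\times\fg^*:\xi\in(\fb')^\perp\}.\]
The image of $T^*\B$ in $\fg^*$ is a closed irreducible cone $\Nil$, whose elements we call \emph{nilpotent}.

A \emph{Schubert cell} is a $B$-orbit $\Omega\subseteq G/P$. For $B'=gBg^{-1}$ we write $\Omega(B')=g\Omega$. The parametrization of cells by root subgroups shows that the conormal space of $\Omega(B')$ at $x$ is $\fp_x^\perp\cap(\fb')^\perp$.

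Let $\Mor_d$ be the scheme of maps $f\colon\PP^1\to G/P$ of degree $d$, where $d$ is a curve class. The tangent bundle $T_{G/P}$ is globally generated, so $\Mor_d$ is smooth, with tangent space $H^0(f^*T_{G/P})$ at $f$. Fix distinct points $t_1,\ldots,t_r\in k\subset\PP^1$.

\begin{definition}\label{def:problem}
A \emph{Schubert problem} consists of a parabolic subgroup $P$, a degree $d$, and Schubert cells $\Omega_1,\ldots,\Omega_r\subseteq G/P$. Its \emph{solutions} for a tuple $(B_1,\ldots,B_r)\in\B^r$ are the maps $f\in\Mor_d$ with $f(t_i)\in\Omega_i(B_i)$ for all $i$. A solution $f$ is \emph{transverse} if the evaluation map
\begin{equation}\label{eq:ev}
H^0(f^*T_{G/P})\longrightarrow\bigoplus_{i=1}^r T_{f(t_i)}(G/P)\big/T_{f(t_i)}\Omega_i(B_i)
\end{equation}
is surjective. The problem is \emph{transverse} for the tuple if all of its solutions are.
\end{definition}

The solution scheme of a transverse problem is empty or smooth of the expected dimension. For $d=0$ the solution scheme is $\bigcap_i\Omega_i(B_i)$, and transversality has its usual meaning. Schubert problems depend only on the root system, so we may choose $G$ with that root system as we please.

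A \emph{counting problem} is a problem of degree zero with $\sum_i\codim\Omega_i=\dim G/P$. Its \emph{intersection number} is the degree of the product of the classes $[\overline{\Omega}_i]$. The Chow ring with its Schubert basis is independent of $k$ \cite{Dem74}, and hence so is this number. The following part of Kleiman's theorem holds in every characteristic.

\begin{theorem}[\cite{Kle74}]\label{thm:kleiman}
General translates of irreducible locally closed subvarieties of $G/P$ have an intersection that is empty or of pure expected dimension.
\end{theorem}

For a counting problem and a general tuple, the closures of the cells therefore meet only within the cells themselves. The solution scheme is finite, and its length is the intersection number. We call a counting problem \emph{deficient} if, for a general tuple, it has fewer solutions than its intersection number. Equivalently, it is not transverse for a general tuple.

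\begin{ex}\label{ex:quadric}
Let $G/P$ be the smooth quadric of dimension $m=3$ in type $B_2$, or of dimension $m=5$ in type $G_2$. Its Schubert divisors are tangent hyperplane sections. General $m$ of these hyperplanes meet in a line, and the intersection number is $2$. If $p=2$, the polar bilinear form of the quadric is alternating in an odd number of variables, so it has a radical. The radical lies in every tangent hyperplane. The polar form then vanishes on our line, and the equation of the quadric restricts to the square of a linear form. There is only one solution, so the problem is deficient.
\end{ex}

\section{Nilpotent Higgs fields detect nontransverse solutions}\label{sec:higgs}

In this section we describe the cokernel of (\ref{eq:ev}) by data that make no reference to $P$, $d$ or the cells.

\begin{definition}\label{def:higgs}
A \emph{Higgs field} is a tuple $\xi=(\xi_1,\ldots,\xi_r)\in(\fg^*)^r$ with $\sum_i\xi_i=0$. We associate to it the rational function
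\[\varphi_\xi(t)=\sum_{i=1}^r\frac{\xi_i}{t-t_i}.\]
The Higgs field is \emph{nilpotent} if $\varphi_\xi(t)\in\Nil$ for all $t\in k\setminus\{t_1,\ldots,t_r\}$. A tuple $(B_1,\ldots,B_r)$ \emph{carries} $\xi$ if $\xi_i\in\fb_i^\perp$ for all $i$. The tuple is \emph{very stable} if it carries no nonzero nilpotent Higgs field.
\end{definition}

Let $\omega$ be the canonical bundle of $\PP^1$, and let $\Delta=[t_1]+\cdots+[t_r]$. The forms $\varphi_\xi\,dt$ are exactly the global sections of $\fg^*\otimes\omega(\Delta)$, and $\xi_i$ is the residue at $t_i$.

\begin{lemma}\label{lem:detect}
A solution $f$ of a Schubert problem for $(B_1,\ldots,B_r)$ fails to be transverse if and only if the tuple carries a Higgs field $\xi\neq 0$ with $\varphi_\xi(t)\in\fp_{f(t)}^\perp$ for all $t\notin\{t_1,\ldots,t_r\}$. In particular, every Schubert problem is transverse for a very stable tuple.
\end{lemma}

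\begin{proof}
Let $\mathcal{E}=f^*T_{G/P}$. The map (\ref{eq:ev}) is not surjective exactly when there are covectors $\xi_i\in\fp_{f(t_i)}^\perp\cap\fb_i^\perp$, not all zero, such that $\sum_i\langle\xi_i,s(t_i)\rangle=0$ for every $s\in H^0(\mathcal{E})$. Taking residues gives an exact sequence
\[H^0(\mathcal{E}^*\otimes\omega(\Delta))\longrightarrow\bigoplus_i\mathcal{E}^*_{t_i}\longrightarrow H^1(\mathcal{E}^*\otimes\omega).\]
By Serre duality the last space is $H^0(\mathcal{E})^*$, and the second map is dual to evaluation. So the condition on the $\xi_i$ says that they are the residues of a section of $\mathcal{E}^*\otimes\omega(\Delta)$. The bundle $\mathcal{E}^*$ is the subbundle of the trivial bundle $\fg^*$ with fibers $\fp_{f(t)}^\perp$, which proves the first statement. The second follows because $\fp_x^\perp\subseteq\Nil$ for every $x$.
\end{proof}

\begin{ex}
Let $G=GL_2$ and $r=4$, so that a tuple consists of four points $x_i\in\B=\PP^1$. If $x_1=x_2$, the constant map with this value satisfies two point conditions, which is one more than transversality allows. If the $x_i$ have the same cross-ratio as the $t_i$, a map of degree one satisfies four point conditions, again one too many. In both cases the tuple is not very stable.
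\end{ex}

\section{Schubert problems are transverse in good characteristic}\label{sec:good}

Throughout this section $p$ is good. We take $G=GL_n$ in type $A$, and $G$ simple and simply connected otherwise. We will bound the dimension of the closed subset
\[\Lambda=\{(B_i,\xi_i)_{i=1}^r\in T^*\B^r:\xi\text{ is a nilpotent Higgs field}\}.\]
The hypothesis on $p$ is used only in the next lemma. It is essential there that the field $L$ may be imperfect.

\begin{lemma}\label{lem:rational}
Let $L$ be a field containing $k$, and let $\eta$ be an $L$-point of $\Nil$. There is an $L$-point $B'$ of $\B$ with $\eta\in(\fb')^\perp$.
\end{lemma}

\begin{proof}
For $GL_n$, the trace form turns the claim into the fact that a nilpotent matrix over $L$ is strictly upper triangular in some basis of $L^n$.

In general we use the following facts about good characteristic \cite[\S\S 2.8, 2.9, 5.9]{Jan04}. There is a nondegenerate invariant form on $\fg$, which identifies $\fb^\perp$ with $\fn$. There are finitely many nilpotent orbits. For each nilpotent $\eta_0\in\fg$ with centralizer $Z$, the orbit map gives an isomorphism $G/Z\to G\cdot\eta_0$. Finally, $Z$ lies in a parabolic subgroup $P_0$ such that $\eta_0$ belongs to the Lie algebra of the unipotent radical of $P_0$.

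By finiteness, $\eta$ is an $L$-point of some orbit $G\cdot\eta_0$. The morphism $G\cdot\eta_0\cong G/Z\to G/P_0$ sends $\eta$ to an $L$-point $x$ with $\eta\in\fp_x^\perp$. The fibration $\B\to G/P_0$ is Zariski locally trivial, so $x$ lifts to an $L$-point $B'$. Then $\eta\in\fp_x^\perp\subseteq(\fb')^\perp$.
\end{proof}

Let $K\supseteq k$ be a field, and let $D$ be a $k$-derivation of $K$. Applying $D$ to the coordinates of a $K$-point $x$ of a $k$-variety gives a tangent vector $Dx$ at $x$. This operation commutes with morphisms defined over $k$.

\begin{lemma}\label{lem:derivative}
If $B',B''$ are $K$-points of $\B$ and $\eta\in(\fb')^\perp\cap(\fb'')^\perp$, then
\[\langle\eta,DB'\rangle=\langle\eta,DB''\rangle.\]
\end{lemma}

\begin{proof}
By the Bruhat decomposition of $G(K)$, the two points are the cosets $gB$ and $g\dot wB$, where $g\in G(K)$ and $\dot w\in G(k)$ represents an element of the Weyl group. Since $D\dot w=0$, the vectors $DB'\in\fg_K/\fb'$ and $DB''\in\fg_K/\fb''$ are both images of $(Dg)g^{-1}\in\fg_K$. Both sides therefore equal $\langle\eta,(Dg)g^{-1}\rangle$.
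\end{proof}

\begin{proposition}\label{prop:dimension}
We have $\dim\Lambda\le rN$.
\end{proposition}

\begin{proof}
Let $Y$ be an irreducible component of $\Lambda$, with its reduced structure, and let $K$ be its function field. The generic point of $Y$ is a $K$-point $(B_i,\xi_i)_i$ of $T^*\B^r$. We claim that the tautological $1$-form $\lambda$ of $T^*\B^r$ restricts to zero at this point of $Y$. By the definition of $\lambda$, the claim is that
\begin{equation}\label{eq:liouville}
\sum_{i=1}^r\langle\xi_i,DB_i\rangle=0
\end{equation}
for every $k$-derivation $D$ of $K$.

The function $\varphi_\xi$ is a $K(t)$-point of $\Nil$. Lemma~\ref{lem:rational} provides a $K(t)$-point of $\B$ whose Lie algebra is annihilated by $\varphi_\xi$. As $\B$ is projective, this point extends to a morphism $F\colon\PP^1_K\to\B$. The form $\varphi_\xi\,dt$ lies generically in the subbundle $F^*T^*_\B\otimes\omega(\Delta)$ of $\fg^*\otimes\omega(\Delta)$, so it is a global section of that subbundle. In particular, its residue $\xi_i$ annihilates the Lie algebra of $F(t_i)$.

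Extend $D$ to the vector field on $\PP^1_K=\PP^1\times_k\Spec K$ that is zero along the first factor. Its image under the differential of $F$ is a global section $DF$ of $F^*T_\B$. Since $Dt_i=0$, the value of this section at $t_i$ is $D(F(t_i))$. The pairing $\langle\varphi_\xi,DF\rangle\,dt$ is thus a global section of $\omega(\Delta)$ on $\PP^1_K$. Its residues sum to zero, that is,
\[\sum_{i=1}^r\langle\xi_i,D(F(t_i))\rangle=0.\]
Applying Lemma~\ref{lem:derivative} to $F(t_i)$, $B_i$ and $\xi_i$ for each $i$ gives (\ref{eq:liouville}).

Hence $\lambda$, and with it $d\lambda$, vanishes on a smooth dense open subset of $Y$. In local coordinates $d\lambda=\sum_j dy_j\wedge dx_j$, which is nondegenerate in every characteristic. A general tangent space of $Y$ is therefore an isotropic subspace of a symplectic space of dimension $2rN$, and $\dim Y\le rN$.
\end{proof}

By Lemma~\ref{lem:detect}, Theorem~\ref{thm:good} reduces to the statement that a general tuple is very stable.

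\medskip
\noindent\emph{Proof of Theorem~\ref{thm:good}.}
The set $\Lambda$ is closed and stable under scaling $\xi$. By Proposition~\ref{prop:dimension}, its projectivization is a closed subset of $\PP(T^*\B^r)$ of dimension at most $rN-1$. The image of this subset in $\B^r$ is closed, and it is not all of $\B^r$ because $\dim\B^r=rN$. The complement of the image is the set of very stable tuples. \qed

\medskip
\noindent\emph{Proof of Theorem~\ref{thm:typeA}.}
The open cells of the three Schubert varieties form a counting problem with intersection number $c_{u,v}^w$. For general flags the varieties meet only within these cells, by Theorem~\ref{thm:kleiman}. Every characteristic is good in type $A$, so the intersection is reduced by Theorem~\ref{thm:good}. \qed

\medskip
Intersections of positive dimension also behave as they do over $\mathbb{C}$.

\begin{cor}
In good characteristic, a nonempty scheme-theoretic intersection of general translates of Schubert varieties in $G/P$ is reduced, normal and Cohen--Macaulay.
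\end{cor}

\begin{proof}
Schubert varieties are normal and Cohen--Macaulay in every characteristic \cite[Chapter 3]{BK05}. The intersection has the expected dimension and $G/P$ is smooth, so the intersection is Cohen--Macaulay. Consider a point at which each of the Schubert varieties is smooth. The cells through this point are transverse, hence so are the varieties, and the intersection is smooth there. The remaining points form a subset of codimension at least two, by normality and Theorem~\ref{thm:kleiman}. Serre's criterion now applies.
\end{proof}

For $w\in S_n$, let $\fn_w$ be the span of the matrix units in positions $(a,b)$ with $a<b$ and $w(a)>w(b)$. In characteristic zero, the next statement is the criterion of Purbhoo \cite{Pur06} (see also \cite{Bel06}) on which the vanishing test of \cite{PR25} is based.

\begin{cor}
Let $k$ have any characteristic. The product $\schub_{w_1}\cdots\schub_{w_r}$ is nonzero in the Chow ring of the complete flag variety $\Fl_n$ if and only if the sum $\sum_i g_i\fn_{w_i}g_i^{-1}$ is direct for some invertible upper triangular matrices $g_i$ over $k$.
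\end{cor}

\begin{proof}
By Theorem~\ref{thm:kleiman}, the product is nonzero exactly when general translates of the corresponding cells meet. The spaces $g\fn_wg^{-1}$ with $g\in B$ are the conormal spaces at the standard flag of the translates of the cell of $w$ through that flag. If general translates meet, they do so transversally, and moving a common point to the standard flag gives a direct sum. Conversely, a direct sum gives a transverse solution. The projection from the variety of pairs (tuple, solution) to $\B^r$ is smooth at that point, so it is dominant.
\end{proof}

\section{Transversality fails in bad characteristic}\label{sec:bad}

We first construct deficient counting problems for $p=2$ and for type $G_2$. The remaining bad primes are handled by showing that Proposition~\ref{prop:dimension} fails.

\subsection{Deficient counting problems}
The tangents to a conic mentioned in the introduction occur inside the Schubert calculus of type $D_4$.

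\begin{proposition}\label{prop:D4}
If $p=2$, there is a deficient counting problem in type $D_4$.
\end{proposition}

\begin{proof}
At first let $p$ be arbitrary. Equip $V=k^8$ with a nondegenerate quadratic form $q$, and call a subspace \emph{singular} if $q$ vanishes on it. Let $G/P$ be the variety of pairs $F_1\subset F_3$ of singular subspaces of dimensions $1$ and $3$. Choose general singular $2$-dimensional subspaces $L_1,L_2$ and a general pair $A_1\subset A_3$ in $G/P$. We impose the three conditions
\begin{equation}\label{eq:D4}
\begin{gathered}
F_3\cap L_i\neq0\ \text{ and }\ F_1\perp L_i\qquad(i=1,2),\\
F_3\cap A_3\neq0\ \text{ and }\ F_1\perp A_1.
\end{gathered}
\end{equation}

Write $V=L_1\oplus L_2\oplus W$ with $W=(L_1\oplus L_2)^\perp$, and decompose vectors accordingly as $x=x_1+x_2+x_W$. The first two conditions say that $F_1$ is a singular line in $W$ and $F_3=M_1\oplus M_2\oplus F_1$, where $M_i\subset L_i$ are lines with $M_1\perp M_2$. Each of $M_1,M_2$ determines the other.

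Since $A_3$ is general, it meets neither $W$ nor $L_1\oplus L_2$, and $q'(x)=q(x_W)$ defines a smooth conic in $\PP(A_3)$. Indeed, these are open conditions, and they hold for a general $3$-dimensional subspace of the graph of an isomorphism $W\to L_1\oplus L_2$ that negates $q$.

Given a solution, take a nonzero $x\in F_3\cap A_3$. Then $x_W$ spans $F_1$, so $[x]$ is determined by the solution. It lies on the conic and on the polar line of the point $\PP(A_1)$. Conversely, let $[x]$ be any such point. From $q(x)=q(x_W)=0$ we get $x_1\perp x_2$. As $x_1$ and $x_2$ are not both zero, there is a unique orthogonal pair of lines $M_1,M_2$ containing them, and so a unique solution. The solutions of (\ref{eq:D4}) thus correspond to the points where a smooth conic meets the polar line of a general point. There are two such points if $p=0$. If $p=2$, the polar line contains the radical of the polar form of $q'$, and there is one such point, as in Example~\ref{ex:quadric}.

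Each condition in (\ref{eq:D4}) is stable under a Borel subgroup, so it defines a union of Schubert cells. The cells that occur are determined by their torus-fixed points and do not depend on $p$. The count for $p=0$ shows that the counting problems formed from these cells have intersection numbers summing to $2$. For $p=2$ they have only one solution in total, so one of them is deficient.
\end{proof}

\begin{ex}\label{ex:G2}
Let $G$ have type $G_2$ and let $p=3$. The exceptional isogeny of $G$ exchanges long and short roots. It induces a bijective morphism between the two $5$-dimensional varieties $G/P$, which carries Schubert divisors to Schubert divisors. Five such divisors have intersection number $2$ on the quadric and $18$ on the other variety. The second problem therefore has at most two solutions, and it is deficient.
\end{ex}

\begin{lemma}\label{lem:levi}
If a Levi subgroup of $G$ has a deficient counting problem, then so does $G$.
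\end{lemma}

\begin{proof}
The given problem lives on a fiber $P/Q$ of a projection $G/Q\to G/P$. Introduce an additional Borel subgroup $B_0$, which after translation lies in $P$, and impose the condition of lying in the dense $B_0$-orbit of $P/Q$.

For general $B_i$, the base point of $G/P$ lies in the open $B_i$-orbit, and $B_i\cap P$ is a Borel subgroup of a Levi factor of $P$. The $B_i$-orbits in $G/Q$ lying over the open orbit map smoothly onto it. They meet $P/Q$ in the Schubert cells for $B_i\cap P$, with the same codimensions. Choosing the orbits that correspond to the given cells produces a counting problem for $G$.

By $P$-equivariance, a general tuple for $G$ induces a general tuple for the Levi subgroup. The finitely many solutions lie in the dense $B_0$-orbit when $B_0\subseteq P$ is general. The two problems thus have the same solution scheme, and it is not reduced.
\end{proof}

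\subsection{An excess of nilpotent Higgs fields}
The next lemma is a converse to the dimension count in the proof of Theorem~\ref{thm:good}. It holds for all $G$ and $p$.

\begin{lemma}\label{lem:sweep}
Let $C\subseteq\Nil^r$ be a closed cone of Higgs fields with $\dim C>rN$. Then every tuple in $\B^r$ carries a nonzero element of $C$.
\end{lemma}

\begin{proof}
For $E\in\B^r$, let $C_E$ be the closed cone of elements of $C$ carried by $E$. Call an irreducible closed set $S\subseteq\B^r$ \emph{excessive} if $\dim C_E>\codim S$ for all $E\in S$. We must show that $\B^r$ is excessive.

The variety of pairs $(E,\xi)$ with $\xi\in C_E$ maps onto $C$, so it has a component of dimension greater than $rN$. This component is closed and stable under scaling $\xi$, so its image in $\B^r$ is closed. The image is excessive by the theorem on fiber dimensions.

Let $S$ be excessive of maximal dimension, and suppose $S\neq\B^r$. By a \emph{line} in $\B^r$ we mean the curve obtained by letting one entry $B_i$ range over the Borel subgroups of a minimal parabolic subgroup $P'\supsetneq B_i$. The lines with a given index $i$ and a given type of $P'$ are the fibers of a $\PP^1$-fibration of $\B^r$. Any two tuples are joined by a chain of lines. So for one of these fibrations, the union $S'$ of the fibers meeting $S$ is larger than $S$. It is closed and irreducible of dimension $\dim S+1$.

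Let $E'\in S'$, and choose $E\in S$ on the same fiber. For $\xi\in C_E$, the condition $\xi_i\in(\fp')^\perp$ is a single linear equation, and it implies $\xi\in C_{E'}$. Therefore
\[\dim C_{E'}\ge\dim C_E-1>\codim S'.\]
Thus $S'$ is excessive, contradicting maximality.
\end{proof}

For the rest of this section, $G$ is adjoint of type $F_4$, $E_6$, $E_7$ or $E_8$, of rank $l$, and $p$ is an odd bad prime. Let $\tilde\fg$ be the Lie algebra of the simply connected cover, with Cartan subalgebra $\tilde\ft$. Normalize the invariant form in characteristic zero so that long roots have square length $2$. It pairs the Chevalley lattices of $\tilde\fg$ and $\fg$ with determinant a power of $2$, up to sign. We may therefore identify $\fg^*$ with $\tilde\fg$, and $\fb^\perp$ with $\fn$.

Grade $\fn=\bigoplus_{j\ge1}\fn_j$ by height, and let $\rho\colon\Gm\to T$ be the cocharacter with weight $j$ on $\fn_j$. Let $e$ be the sum of the simple root vectors, and let $Z$ be its centralizer in $G$. By the Bruhat decomposition, $B$ is the only Borel subgroup with $e\in\fb^\perp$. So $Z\subseteq B$, and then $Z\subseteq U$ because $G$ is adjoint. We use two known facts.
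\begin{enumerate}
\item[(R1)] We have $\dim Z=l$ \cite{Spr66,Ken87}.
\item[(R2)] Since $p$ is bad, $\ad e\colon\fn\to\fn_{\ge2}$ is not surjective \cite{Spr66}.
\end{enumerate}
Concretely, (R2) holds because the $p$-th power $e^{[p]}$ is a nonzero element of $\fn_p$ commuting with $e$, while $\dim\fn_p=\dim\fn_{p+1}$.

The cocharacter $\rho$ scales $e$, so it normalizes $Z$. Let $\nu$ be the sum of its weights on $\Lie Z$.

\begin{lemma}\label{lem:weights}
We have $\nu>N$.
\end{lemma}

\begin{proof}
The variety $U/Z$ is smooth and affine, and conjugation by $\rho$ contracts it to its base point. So $k[U/Z]$ is a graded polynomial ring. The degrees $a_1\le\cdots\le a_{N-l}$ of its generators are the weights of $\rho$ on $\fn/\Lie Z$.

The map $U/Z\to\fn_{\ge2}$ given by $uZ\mapsto\Ad(u)e-e$ is injective, and hence dominant by (R1). It is $\Gm$-equivariant if $\fn_j$ is given weight $j-1$. Let $b_1\le\cdots\le b_{N-l}$ be these shifted weights. We obtain an injection of graded rings $k[\fn_{\ge2}]\to k[U/Z]$.

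The images of the first $j$ generators are algebraically independent, and they involve only generators of $k[U/Z]$ of degree at most $b_j$. Hence $a_j\le b_j$ for every $j$. If equality always held, the two rings would have the same Hilbert series. The map would then be an isomorphism, and its differential at the base point would be surjective, contradicting (R2). Therefore $\sum_ja_j<\sum_jb_j$. If $\sigma$ is the sum of the heights of the positive roots, this inequality reads $\sigma-\nu<\sigma-N$.
\end{proof}

By (R1), the orbit $O=G\cdot e$ has dimension $2N$, so it is open in $\Nil$. It is stable under scaling. The stabilizer of the line $ke$ is $H=\rho(\Gm)Z\subseteq B$. The natural map $\pi\colon G/H\to\PP(O)$ is a bijective equivariant morphism of homogeneous spaces, and so it is finite.

\begin{lemma}\label{lem:curve}
There is a nonconstant morphism $\PP^1\to G/H$.
\end{lemma}

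\begin{proof}
Let $e^-\in O$ be the sum of the root vectors of the negative simple roots. The cone $\Nil$ has codimension $l$ in $\tilde\fg$, so it contains a nonzero element of $\tilde\ft\oplus k(e+e^-)$. No nonzero element of $\tilde\ft$ is nilpotent. Hence $e+h+e^-$ is nilpotent for some $h\in\tilde\ft$. For $t\neq0$ we have
\[e+th+t^2e^-=t\,\Ad(\rho(t)^{-1})(e+h+e^-).\]
The left side is thus nilpotent for all $t$. It lies in the open orbit $O$ at $t=0$, hence for general $t$, and hence for all $t$ by the displayed identity. Its leading coefficient also lies in $O$, so it defines a nonconstant morphism $\PP^1\to\PP(O)$.

Pull back $\pi$ along this morphism, and normalize the reduced curve so obtained. The result is purely inseparable over $\PP^1$, so it is isomorphic to $\PP^1$. It maps nontrivially to $G/H$.
\end{proof}

\begin{proposition}\label{prop:odd}
For $G$ and $p$ as above, there is an $r$ such that, for any distinct $t_1,\ldots,t_r$, some Schubert problem on $\B$ is not transverse for a general tuple.
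\end{proposition}

\begin{proof}
The unipotent group $Z$ has no nontrivial characters, so a character of $H$ is determined by its weight on $\rho$. The line $ke$ has weight $1$, and $\det(\fg/\Lie H)$ has weight $-\nu$. Therefore $\det T_{G/H}=\pi^*\mathcal{O}(\nu)$.

Let $\psi\colon\PP^1\to G/H$ be nonconstant, let $m>0$ be the degree of $\pi\psi$, and put $r=m+2$. The scheme of maps from $\PP^1$ to a smooth variety has dimension at least $\chi(\psi^*T)$ at $\psi$ \cite[\S II.1]{Kol96}. So $\psi$ lies in an irreducible family $R$ of maps with
\[\dim R\ge m\nu+\dim G/H=m\nu+2N-1.\]
Fix an embedding $\B\subseteq\PP^a$. The composites of the members of $R$ with $G/H\to\B$ have a common degree $\delta$ in $\PP^a$.

Let $C$ be the cone of Higgs fields $\xi$ for which there is a map $F\colon\PP^1\to\B$ of degree at most $\delta$ with $(F(t),\varphi_\xi(t))\in T^*\B$ for all $t\notin\{t_1,\ldots,t_r\}$. Taking residues shows that $C\subseteq\Nil^r$. To see that $C$ is closed, describe $F$ by a nonzero $(a+1)$-tuple of polynomials of degree at most $\delta$, allowing common factors. Such tuples up to scale form a projective space. The requirement that the equations of $T^*\B\subseteq\PP^a\times\fg^*$ hold identically in $t$ is a closed condition on the tuple and $\xi$. So $C$ is the projection of a closed set along a projective space.

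For $\psi'\in R$, the map $\pi\psi'$ is given by a $\fg^*$-valued polynomial $\Phi(t)$ of degree $m$, unique up to scale. It determines $\psi'$, because $\pi$ is injective. As $m=r-2$, the function $\Phi(t)/\prod_i(t-t_i)$ equals $\varphi_\xi$ for a Higgs field $\xi$, and $\xi\in C$. By Lemma~\ref{lem:weights},
\[\dim C\ge\dim R+1\ge m\nu+2N>rN.\]

By Lemma~\ref{lem:sweep}, every tuple carries a nonzero $\xi\in C$. A corresponding map $F$ solves the Schubert problem given by its own degree and the $B_i$-orbits of the points $F(t_i)$. This solution is not transverse, by Lemma~\ref{lem:detect}. Only finitely many Schubert problems on $\B$ with $r$ conditions have degree at most $\delta$. For each of them, the tuples at which it is not transverse form a constructible set. These sets cover $\B^r$, so one of them contains a dense open set.
\end{proof}

It remains to check that these constructions reach every bad prime.

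\medskip
\noindent\emph{Proof of Theorem~\ref{thm:bad}.}
A connected Dynkin diagram not of type $A$ has a subdiagram of type $B_2$, $G_2$ or $D_4$. So for $p=2$ the theorem follows from Example~\ref{ex:quadric}, Proposition~\ref{prop:D4} and Lemma~\ref{lem:levi}. Example~\ref{ex:G2} treats type $G_2$ with $p=3$, and Proposition~\ref{prop:odd} treats all other cases. \qed

\begin{remark}
We do not know whether transversality fails in degree zero for $F_4$, $E_6$, $E_7$, $E_8$ with $p=3$, or for $E_8$ with $p=5$. By Lemma~\ref{lem:sweep} and the proof of Theorem~\ref{thm:good}, this can be studied by a dimension count of Higgs fields whose residues annihilate a common Borel subalgebra.
\end{remark}

\section{Schubert Galois groups over \texorpdfstring{$\mathbb{Q}$}{Q} and \texorpdfstring{$\mathbb{C}$}{C} agree}\label{sec:galois}

We return to type $A$ and work over $\mathbb{Z}$. Let $w_1,\ldots,w_r\in S_n$ have lengths summing to $\binom n2$ and intersection number $c>0$. Put $M=(\Fl_n)^r$. Let $I\subseteq\Fl_n\times M$ be the scheme of tuples $(F,E^1,\ldots,E^r)$ with $F\in X_{w_i}(E^i)$ for all $i$. Let $I^\circ\subseteq I$ be the open subscheme on which $F$ lies in all of the open cells. Both $I^\circ$ and $M$ are smooth over $\mathbb{Z}$, of the same relative dimension. The map $I^\circ\to M$ is \'etale exactly at the transverse solutions.

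For $K=\mathbb{Q}$ or $\mathbb{C}$, the \emph{Galois group over $K$} is the Galois group of the extension of $K(M)$ generated by all solutions for the generic tuple. We show that the two groups agree by proving that the field of constants of this extension is unramified at every prime.

\medskip
\noindent\emph{Proof of Theorem~\ref{thm:galois}.}
The points of $I$ that lie outside $I^\circ$, or at which $I^\circ\to M$ is not \'etale, form a closed set. Since $I\to M$ is proper, the complement $M^\circ$ of its image is open. Over $M^\circ$ the map $I\to M$ is finite \'etale of degree $c$. By Theorems~\ref{thm:good} and~\ref{thm:kleiman}, $M^\circ$ meets every fiber of $M\to\Spec\mathbb{Z}$.

Let $J$ be a connected component of the scheme over $M^\circ$ that parametrizes orderings of the $c$ solutions. Then $J\to M^\circ$ is a finite \'etale Galois cover, whose group $\Gamma$ is the Galois group over $\mathbb{Q}$. The scheme $J$ is smooth over $\mathbb{Z}$, so it is normal and integral. Let $K_0$ be the algebraic closure of $\mathbb{Q}$ in its function field, and let $\mathfrak{o}$ be the ring of integers of $K_0$.

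By normality, $J$ is a scheme over $\mathfrak{o}$, and it is flat over $\mathfrak{o}$ because it is torsion-free. The induced map $J\to M^\circ\times\Spec\mathfrak{o}$ is finite and dominant, since its target is integral and finite over $M^\circ$. It is therefore surjective. Consequently, each maximal ideal $\mathfrak{q}$ of $\mathfrak{o}$ lies under some point $x\in J$. Let $p$ be the residue characteristic. By faithful flatness, $\mathfrak{o}_{\mathfrak{q}}/(p)$ embeds in $\mathcal{O}_{J,x}/(p)$, which is reduced because $J$ is smooth over $\mathbb{Z}$. So $\mathfrak{q}$ is unramified.

By Minkowski's theorem, $K_0=\mathbb{Q}$. Hence $J_{\mathbb{C}}$ is connected, and the Galois group over $\mathbb{C}$ is all of $\Gamma$. \qed

\medskip
We close with a count over finite fields. Vakil proved a statement of this kind for Grassmannians \cite{Vak06b}.

\begin{cor}
Let $q$ range over the powers of the primes outside a suitable finite set. The proportion of $r$-tuples of complete flags in $\mathbb{F}_q^n$ for which the problem has exactly $c$ solutions, all defined over $\mathbb{F}_q$, is $1/|\Gamma|+O(q^{-1/2})$.
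\end{cor}

\begin{proof}
Since $J_{\mathbb{Q}}$ is geometrically irreducible, so is $J_{\mathbb{F}_p}$ for all but finitely many $p$. The Lang--Weil estimate then gives $|J(\mathbb{F}_q)|=q^{rN}(1+O(q^{-1/2}))$. A point of $M^\circ(\mathbb{F}_q)$ has $|\Gamma|$ preimages in $J(\mathbb{F}_q)$ if all of its solutions are rational, and none otherwise. The tuples outside $M^\circ$ form a proportion $O(q^{-1})$.
\end{proof}

\appendix
\section{Deficient counting problems used in this paper}

Figure~\ref{fig:examples} lists the problems from which Lemma~\ref{lem:levi} produces all of our examples in degree zero.

\begin{figure}[ht]
\begin{center}
\begin{tabular}{|c|c|p{2.1in}|c|c|}
\hline
\textbf{Type} & $p$ & \textbf{Problem} & \textbf{Predicted} & \textbf{Actual}\\ \hline\hline
$B_2$ & $2$ & three divisors on the quadric (Example~\ref{ex:quadric}) & $2$ & $1$\\ \hline
$G_2$ & $2$ & five divisors on the quadric (Example~\ref{ex:quadric}) & $2$ & $1$\\ \hline
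$D_4$ & $2$ & the conditions (\ref{eq:D4}) (Proposition~\ref{prop:D4}) & $2$ & $1$\\ \hline
$G_2$ & $3$ & five divisors on the adjoint variety (Example~\ref{ex:G2}) & $18$ & $\le2$\\ \hline
\end{tabular}
\end{center}
\caption{Predicted and actual numbers of solutions.}\label{fig:examples}
\end{figure}

\end{document}
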